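\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\LL{\mathcal{L}}
\newcommand\DD{\mathcal{D}}
\newcommand\FF{\mathcal{F}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Hypothesis H for polynomial progressions]{Hypothesis H for polynomial progressions after inverting one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\ldots,P_k$ be admissible integer polynomials of degree at most $d$ with non-constant differences. We show that $x+P_1(y),\ldots,x+P_k(y)$ are simultaneously prime for a Zariski dense set of $(x,y)$ over the ring $\Z[1/\ell]$, for every prime $\ell$ with at most $C(k,d)$ exceptions. There is no further condition on degrees, leading coefficients or constant terms. The main step is an unconditional form of the Green--Tao--Ziegler theorem in very short intervals: to any given accuracy, the primes up to $X$ are Gowers uniform on average over $\ell$-adic intervals with $X^{\eps}$ elements, for most $\ell$ in any large finite set of primes. The proof combines concatenation of box norms with the $p$-adic Subspace Theorem.
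\end{abstract}

\maketitle

\section{Introduction}

Call polynomials $P_1,\ldots,P_k \in \Z[y]$ \emph{admissible} if for each prime $p$ there are integers $x,y$ for which no $x+P_j(y)$ is divisible by $p$. The basic conjecture about polynomial patterns in the primes is the following consequence of Schinzel's Hypothesis H \cite{ss}.

\begin{conjecture}[Hypothesis H for polynomial progressions]\label{conj}
Let $P_1,\ldots,P_k \in \Z[y]$ be admissible, with $P_i-P_j$ non-constant for $i \neq j$. Then there are infinitely many $(x,y) \in \Z^2$ for which $x+P_1(y),\ldots,x+P_k(y)$ are all prime.
\end{conjecture}

The condition on the differences excludes problems of twin prime type. The case $P_j(y)=jy$ is the theorem of Green and Tao \cite{gt-primes}, and the general linear case follows from the work of Green, Tao and Ziegler \cite{linprimes}, \cite{mobius}, \cite{gtz}. In higher degree, Tao and Ziegler have settled two cases.

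\begin{theorem}[Polynomial patterns in the primes]\label{tz-thm}\cite{tz}, \cite{tz-patterns}
Conjecture \ref{conj} holds if $P_1(0)=\ldots=P_k(0)=0$. It also holds if all the differences $P_i-P_j$, $i \neq j$, have the same degree.
\end{theorem}

The first case is transferred from the polynomial Szemer\'edi theorem, and depends on the pattern collapsing to a point at $y=0$; see \cite{lmpp} for a multi-dimensional version. The second comes with an asymptotic formula, made quantitative by Matthiesen, Ter\"av\"ainen and Wang \cite{mtw}. Other known cases of Hypothesis H in several variables are surveyed in \cite{aw}.

A typical pattern covered by neither case is
\begin{equation}\label{example}
x, \quad x+y, \quad x+2y+6, \quad x+y^{100}+2.
\end{equation}
When $x$ has size $X$, the natural size of $y$ is $X^{1/100}$, so the first three terms lie in a very short interval. One is thus led to ask for the results of \cite{linprimes} on intervals of length $X^\eps$. Tao and Ziegler raised this problem in \cite[\S 4]{tz-multi}, and suggested that it would probably require a hypothesis such as the Generalised Riemann Hypothesis. Unconditionally, Gowers uniformity of the primes is known in almost all intervals of length $X^{1/3+\eps}$ \cite{mrstt}, and the prime number theorem in almost all intervals of length $X^{2/15+\eps}$ \cite{gm}.

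We show that this obstacle can be present at only boundedly many places of $\Q$. As a result the conjecture becomes provable, for all patterns, once a single prime is inverted. Recall that the prime elements of $\Z[1/\ell]$ are the numbers $\pm \ell^m p$ with $m \in \Z$ and $p \neq \ell$ prime.

\begin{theorem}[Hypothesis H after inverting one prime]\label{main}
Let $P_1,\ldots,P_k \in \Z[y]$ be admissible polynomials of degree at most $d$, with $P_i-P_j$ non-constant for $i \neq j$. Then for every prime $\ell$, with at most $C(k,d)$ exceptions, the pairs $(x,y) \in \Z[1/\ell]^2$ for which
$$x+P_1(y),\ldots,x+P_k(y)$$
are all prime elements of $\Z[1/\ell]$ form a Zariski dense subset of the plane.
\end{theorem}

We do not prove Conjecture \ref{conj} over $\Z$ itself. As in Heath-Brown's theorem on primitive roots \cite{hb}, the exceptions are bounded in number, but the proof does not identify them.

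Theorem \ref{main} follows from a counting result. We may assume $k \geq 2$, and after the substitution $x \mapsto x-P_1(y)$ that $P_1=0$. Write $P_j(a,b) := b^d P_j(a/b)$ for the homogenisation of $P_j$ in degree $d$. Let $A$ be twice the sum of the absolute values of all the coefficients of the $P_j$. Let $B$ be the product of those primes which are at most $2kd$, or modulo which some $P_i-P_j$ with $i\neq j$ is constant. For a large integer $M$ and a prime $\ell$, put $X := AM^d$, and let $b_\ell$ be the largest power of $\ell^{\phi(B)}$ not exceeding $M$. With $\theta(n) := \log n$ for $n$ prime and $\theta(n):=0$ otherwise, set
$$ \mathcal{A}_\ell(M) := \E_{X < x \leq 2X}\, \E_{1 \leq a \leq M} \prod_{j=1}^k \theta\big(x+P_j(a,b_\ell)\big),$$
where $\E$ denotes an average. The expected value of this expression is the singular series
$$ \mathfrak{S}_\ell := \beta_\ell(0) \prod_{p \neq \ell} \beta_p(1), \qquad \beta_p(b) := \E_{x,a \in \Z/p\Z} \prod_{j=1}^k \frac{p}{p-1} 1_{x+P_j(a,b) \neq 0}.$$
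By homogeneity $\beta_p(b)=\beta_p(1)$ when $p \nmid b$. All the factors are positive, and $\beta_p(1) = 1+O(p^{-2})$, so $0 < \mathfrak{S}_\ell < \infty$.

\begin{theorem}[The Bateman--Horn count at most places]\label{count}
For all $k \geq 2$, $d \geq 1$ and $\eta>0$ there is $T=T(k,d,\eta)$ with the following property. If $P_1=0,P_2,\ldots,P_k$ are as in Theorem \ref{main}, and $\LL$ is a finite set of at least $T$ primes, then
$$ \limsup_{M \to \infty}\ \E_{\ell \in \LL} \left| \frac{\mathcal{A}_\ell(M)}{\mathfrak{S}_\ell} - 1 \right| \leq \eta.$$
\end{theorem}

Here $d$ may exceed the degrees of the polynomials, so the theorem has content even for linear patterns. For instance, with $P_j(y) = (j-1)y$ it counts $k$-term progressions of primes of size $X$ whose difference is divisible by $b_\ell^{d-1}$. Such a progression lies in an $\ell$-adic interval containing only $O_\ell(X^{1/d})$ integers of that size.

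The proof uses the framework of \cite{tz-patterns}: van der Corput differencing, the concatenation theorem of \cite{tz-concat}, transference, and the global Gowers uniformity of the primes. In \cite{tz-patterns} the assumption on the degrees ensures that the directions produced by differencing together fill out the whole interval $[1,X]$. Here they may all be multiples of $b_\ell^{d-1}$, and for any one $\ell$ we can say nothing. The new step is to concatenate across different primes $\ell$. Suppose that the primes have local structure at many places. Then they have structure along sums of directions taken from several places. By the Subspace Theorem, a real number can be very close to fractions with denominators $b_\ell^{d-1}$ for $4d$ different $\ell$ only if it is close to a fraction with bounded denominator. This forces those sums to fill out $[1,X]$, and global structure is excluded by \cite{linprimes}. The argument needs no zero density estimate.

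Our use of the Subspace Theorem is in the style of Corvaja and Zannier \cite{cz}. The passage to unbounded functions adapts the Hahn--Banach argument of Gowers \cite{gowers} and of Reingold, Trevisan, Tulsiani and Vadhan \cite{rttv}. It also uses Zhao's observation \cite{zhao} that averages of dual functions are closed under products, and a second moment comparison of the kind introduced by Conlon, Fox and Zhao \cite{cfz}.

\section{The local-to-global principle}\label{principle}

Throughout, $M$ tends to infinity, and a quantity is \emph{fixed} if it does not depend on $M$. Implied constants may depend on any fixed quantity unless subscripts indicate otherwise. All estimates are uniform in the residue classes modulo $W$ that appear.

Fix $d \geq 1$. Let $w \leq \log\log\log M$ tend to infinity with $M$, and put $W := \prod_{p \leq w} p$. Let $N \asymp M^d$ be a multiple of $W^d$, and set
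$$ G := \Z/N\Z, \qquad \Gamma := W^d G, \qquad Z := |\Gamma| = N/W^d.$$
We write $G_r$ for the coset $r+WG$. Inner products and $L^p$ norms refer to the uniform probability measure on $G_r$. In this section $b_\ell$ may be any power of $\ell$ with $M \ll b_\ell \leq M$.

For finite non-empty multisets $Q_1,\ldots,Q_s$ of multiples of $W$, the \emph{box norm} of $f: G_r \to \R$ is given by
$$ \|f\|_{Q_1,\ldots,Q_s}^{2^s} := \E_{x \in G_r} \E_y \prod_{\omega \in \{0,1\}^s} f(x+\omega \cdot y).$$
Here the $y_i$ are independent, and $y_i$ is the difference of two independent uniform elements of $Q_i$. If the tuple $(Q_1,\ldots,Q_s)$ is itself random and we average the right-hand side over it, we obtain an \emph{averaged box norm}. Every averaged box norm obeys the Gowers--Cauchy--Schwarz inequality
\begin{equation}\label{gcs}
\Big| \E_x \E_y \prod_\omega f_\omega(x+\omega \cdot y) \Big| \leq \prod_\omega \|f_\omega\|.
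\end{equation}
In particular, adding a direction cannot decrease the norm. Writing $\Delta_y f(x) := f(x)f(x+y)$, we also have
\begin{align}
\|f\|_{Q_1,\ldots,Q_s}^{2^s} &= \E_{y_2,\ldots,y_s} \big\| \E_{q \in Q_1} (\Delta_{y_2} \cdots \Delta_{y_s} f)(\cdot+q) \big\|_2^2, \label{square}\\
\|f\|_{Q_1,\ldots,Q_s}^{2^s} &= \E_{y_1} \|\Delta_{y_1} f\|_{Q_2,\ldots,Q_s}^{2^{s-1}} \qquad (s \geq 2). \label{induct}
\end{align}

\begin{definition}[Local and global norms]\label{norms}
Fix $n \geq 0$, $s \geq 2$ and $0<\delta \leq 1$, together with non-zero homogeneous polynomials $R_1,\ldots,R_s \in \Z[h_1,\ldots,h_n,b]$ of degree $d-1$. Let $V$ be the set of multiples of $W$ in $[-\delta M,\delta M]$. The \emph{local norm} $\|f\|_{(\ell)}$ at the prime $\ell$ is the averaged box norm with
$$ Q_i = \{ R_i(h,b_\ell) u : u \in V \}, \qquad h \text{ uniform in } V^n.$$
The \emph{global norm} $\|f\|_{U^m}$ is the box norm with $Q_1=\ldots=Q_m=\Gamma$.
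\end{definition}

The simplest example is $R_1=\ldots=R_s=b^{d-1}$. The local norm is then the $U^s$ norm on progressions of difference $Wb_\ell^{d-1}$ and length about $\delta M/W$, averaged over all such progressions in $G_r$.

We use three known results. A \emph{progression of rank $m$} is a multiset $Q=\{ \sum_{j \leq m} z_j v_j : z_j \in \Z, |z_j| \leq L_j\}$, and $\eps Q$ is obtained by replacing each $L_j$ with $\eps L_j$.

\begin{theorem}[Bessel inequality for box norms]\label{bessel}\cite[Theorem 1.24]{tz-concat}
For all $s,m \geq 1$ and $\eta>0$ there is $\eps>0$ such that the following holds. Let $Q_{\iota,i} \subset W\Z$, for $\iota$ in a finite set $I$ and $1 \leq i \leq s$, be progressions of rank at most $m$. If $g: G_r \to [-1,1]$ and $\E_{\iota \in I} \|g\|_{Q_{\iota,1},\ldots,Q_{\iota,s}} \geq \eta$, then
$$ \E_{\iota,\iota' \in I} \|g\|_{(\eps Q_{\iota,i} + \eps Q_{\iota',i'})_{1 \leq i,i' \leq s}} \geq \eps.$$
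\end{theorem}

See \cite{kkl} for quantitative results of this type. Below, $e(\alpha) := e^{2\pi i \alpha}$.

\begin{theorem}[Weyl's inequality]\label{weyl}\cite[\S 8 and erratum]{gt-orbits}
There is $C_0=C_0(d,n) \geq 1$ such that the following holds. Let $\Phi(z)=\sum_\gamma \Phi_\gamma z^\gamma$ be a real polynomial of degree at most $d$ in $n+1$ variables, let $0<\rho \leq 1$, and suppose that $e(\Phi(z))$ has average at least $\rho$ in magnitude over the integer box $|z_j| \leq L_j$. Then either $\min_j L_j \ll_{d,n} \rho^{-C_0}$, or there is a positive integer $q \ll_{d,n} \rho^{-C_0}$ with
$$ \|q\Phi_\gamma\|_{\R/\Z} \ll_{d,n} \rho^{-C_0} \prod_j L_j^{-\gamma_j} \qquad \text{for all } \gamma \neq 0.$$
\end{theorem}

\begin{theorem}[Subspace Theorem]\label{subspace}\cite{schlickewei}, \cite{bilu}
Let $S$ be a finite set of places of $\Q$ containing $\infty$. For each $v \in S$ let $L_{v,1},\ldots,L_{v,m}$ be linearly independent rational linear forms in $m$ variables, and let $\eps>0$. Then the $S$-integral vectors $\xi \in \Q^m$ with
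$$ \prod_{v \in S} \prod_{j=1}^m |L_{v,j}(\xi)|_v \leq \Big( \prod_{v \in S} \max(1,|\xi_1|_v,\ldots,|\xi_m|_v) \Big)^{-\eps}$$
lie in finitely many proper subspaces of $\Q^m$.
\end{theorem}

We first prove the principle for bounded functions.

\begin{proposition}[Unweighted local-to-global principle]\label{unweighted}
There is $s'=s'(d,n,s) \geq s$, and for each $0<\eta \leq 1$ there is $T_0=T_0(d,n,s,\eta)$, with the following property. Fix $R_1,\ldots,R_s$, $\delta$ and a finite set $\LL$ of at least $T_0$ primes. Then there is a fixed $\kappa>0$ such that, for large $M$ and all $g: G_r \to [-1,1]$,
$$ \E_{\ell \in \LL} \|g\|_{(\ell)} \geq \eta \quad \implies \quad \|g\|_{U^{s'}} \geq \kappa.$$
\end{proposition}

It will be important that $s'$ does not depend on $\eta$, and that $\kappa$ does not depend on $W$. The arithmetic input is the next lemma.

\begin{lemma}[Incompatibility of places]\label{incompatible}
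Let $\ell_1,\ldots,\ell_{4d}$ be distinct primes. There is a constant $D$, depending only on these primes, such that the following holds for all $M \geq 3$. Let $\xi_1,\ldots,\xi_{4d} \in [-1,2]$ be rationals such that the denominator of $\xi_j$ is a power of $\ell_j$ not exceeding $M^{d-1}$, and $|\xi_j-\xi_1| \leq M^{1/2-d}$, for each $j$. Then some $\xi_j$ has denominator at most $D$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{subspace} with $S=\{\infty,\ell_1,\ldots,\ell_{4d}\}$. At $\infty$ use the forms $\xi_1,\xi_2-\xi_1,\ldots,\xi_{4d}-\xi_1$, and at the finite places use the coordinates. At $\ell_j$, every coordinate other than $\xi_j$ is integral. So the double product is at most
$$ 2 M^{-(4d-1)(d-1/2)} M^{4d(d-1)} = 2M^{-d-1/2},$$
while the product of maxima is at most $2M^{4d(d-1)}$. The hypothesis therefore holds with $\eps=1/(4d)$. Hence $\sum_j c_j \xi_j=0$ for one of finitely many non-zero integer vectors $c$. If $c_j \neq 0$, this relation shows that $c_j\xi_j$ is integral at $\ell_j$, so the denominator of $\xi_j$ divides $c_j$.
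\end{proof}

Next we show that sums of directions from different places are spread over $\Gamma$. Let $e_i \leq d-1$ be the least degree in $h$ of a monomial of $R_i$. Fix $0<\delta' \leq \delta$, and let $V_i \subset V$ be the set of multiples of $W^{d-e_i}$ in $[-\delta'M,\delta'M]$. For $h \in V^n$ and $u \in V_i$, the product $R_i(h,b_\ell)u$ is a multiple of $W^d$ of size $O(N)$.

\begin{lemma}[Spreading]\label{spread}
There is a power of two $t=t(d,n)$ with the following property. Fix distinct primes $\ell_1,\ldots,\ell_t$ and indices $1\leq i_1,\ldots,i_t \leq s$. For $\mathbf{h}=(h^{(1)},\ldots,h^{(t)}) \in (V^n)^t$, let $\mu_{\mathbf h}$ be the law of the integer
$$ W^{-d} \sum_{j=1}^t R_{i_j}(h^{(j)},b_{\ell_j}) u_j,$$
where the $u_j \in V_{i_j}$ are independent and uniform. Then for large $M$
$$ \E_{\mathbf h} \int_0^1 |\widehat{\mu}_{\mathbf h}(\alpha)|^2 \, d\alpha \ll \frac1Z.$$
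\end{lemma}

\begin{proof}
The left-hand side equals $\int_0^1 \prod_{j \leq t} F_j(\alpha)\,d\alpha$, where
$$ F_j(\alpha) := \E_{h \in V^n} \big| \E_{u \in V_{i_j}} e\big(\alpha W^{-d} R_{i_j}(h,b_{\ell_j}) u\big) \big|^2 \in [0,1].$$
Let $\mathcal{B}_\rho$ be the set of $\alpha \in [0,1]$ for which $F_j(\alpha) \geq \rho$ for at least $4d$ values of $j$. With $C_1 := 40d^2C_0$, we claim that
\begin{equation}\label{level}
\operatorname{meas}(\mathcal{B}_\rho) \ll \rho^{-C_1}/Z \qquad (0<\rho \leq 1).
\end{equation}
Outside $\mathcal{B}_\rho$ the integrand is at most $\rho^{t-4d}$. So if $t>4d+C_1$, the lemma follows from \eqref{level} by summing over dyadic $\rho$.

In proving \eqref{level} we may assume $\rho^{-C_1} \leq Z$, and hence
\begin{equation}\label{rho}
\rho^{-(4d+1)C_0} \ll M^{1/8}.
\end{equation}
Suppose that $F_j(\alpha) \geq \rho$, and abbreviate $i=i_j$, $b=b_{\ell_j}$. Write $h=Wz$ and $u=W^{d-e_i}z_0$. The phase becomes $\alpha R'(z) z_0$, where $R'(z) := W^{-e_i}R_i(Wz,b)$. Some monomial of $R'$ of degree $e_i$ has coefficient $cb^{d-1-e_i}$, with $c$ a fixed non-zero integer. Expanding the square and fixing one of the two copies of $z_0$, we find $z_0'$ with
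$$ \big|\E_{z,z_0} e\big(\alpha R'(z)(z_0-z_0')\big)\big| \geq \rho.$$
The coordinates of $z$ have ranges $\asymp M/W$, and $z_0$ has range $\asymp M/W^{d-e_i}$. By \eqref{rho} the first alternative of Theorem \ref{weyl} cannot occur. So there is $q \ll \rho^{-C_0}$ with
$$ \| q c b^{d-1-e_i} \alpha \|_{\R/\Z} \ll \rho^{-C_0} W^d/M^{e_i+1}.$$
Since $b \asymp M$ and $Z \asymp M^d/W^d$, this places $\alpha$ within $O(\rho^{-C_0}/Z)$ of a fraction with denominator $q_j b_{\ell_j}^{d-1}$, where $q_j := q|c| \ll \rho^{-C_0}$.

Now let $\alpha \in \mathcal{B}_\rho$, and let $q_* \ll \rho^{-4dC_0}$ be the product of the $q_j$ over $4d$ such indices. For each of them, the fractional part of $q_*\alpha$ lies within $O(\rho^{-(4d+1)C_0}/Z)$ of a fraction $\xi_j$ with denominator dividing $b_{\ell_j}^{d-1}$. By \eqref{rho} this distance is $o(M^{1/2-d})$, so Lemma \ref{incompatible} shows that some $\xi_j$ has denominator $O(1)$. For each $q_*$, this confines $\alpha$ to a set of measure $O(\rho^{-(4d+1)C_0}/Z)$. Summing over $q_*$ gives \eqref{level}.
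\end{proof}

\begin{proof}[Proof of Proposition \ref{unweighted}]
Take $t$ from Lemma \ref{spread} and put $s' := s^t$. For $\iota=(\ell,h) \in \LL \times V^n$, let $Q_{\iota,i}$ be the progression in Definition \ref{norms}. The hypothesis and H\"older's inequality give $\E_\iota \|g\|_{Q_{\iota,1},\ldots,Q_{\iota,s}} \geq \eta^{2^s}$. Applying Theorem \ref{bessel} a total of $\log_2 t$ times, we obtain $\eps,\eps_1>0$, depending only on $s,t,\eta$, such that
$$ \E_{\iota_1,\ldots,\iota_t} \|g\|_{(\eps Q_{\iota_1,i_1}+\ldots+\eps Q_{\iota_t,i_t})_{1 \leq i_1,\ldots,i_t \leq s}} \geq \eps_1.$$
Set $T_0 := \lceil t^2/\eps_1 \rceil$. Tuples in which a prime is repeated then contribute at most $\eps_1/2$. So there are distinct $\ell_1,\ldots,\ell_t \in \LL$ for which the average over $\mathbf h$ is at least $\eps_1/2$. The average of the $2^{s'}$-th power of the norm is then at least $2\eps_2 := (\eps_1/2)^{2^{s'}}$.

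We now shrink each of the $s'$ directions $Q=\sum_j \eps Q_{\iota_j,i_j}$ to the multiset
$$Q' := \Big\{ \sum_j R_{i_j}(h^{(j)},b_{\ell_j})u_j : u_j \in V_{i_j} \Big\}.$$
Translation by an element of $Q'$ moves the uniform measure on $Q$ by $O_t(\delta'/(\eps\delta))+o(1)$ in total variation. Averaging over $Q$ is a contraction on $L^2$. Hence for any $F$ bounded by $1$,
$$ \|\E_{q \in Q} F(\cdot+q)\|_2 \leq \|\E_{q \in Q'} F(\cdot+q)\|_2 + O_t(\delta'/(\eps\delta))+o(1).$$
Choose $\delta'$ small enough and apply this, through \eqref{square}, to each direction in turn. The $2^{s'}$-th power of the box norm along the $Q'$ then has average at least $\eps_2$.

By Lemma \ref{spread} and Markov's inequality, we can choose $\mathbf h$ so that this power is at least $\eps_2/2$, while $\int_0^1 |\widehat{\mu}_{\mathbf h}|^2 \ll 1/Z$ for all $s'$ directions. The difference of two independent samples of $\mu_{\mathbf h}$ then takes each value with probability $O(1/Z)$, and it has size $O(Z)$. So each increment $y_i$ in the box norm lies in $\Gamma$, and its law is at most a fixed multiple of the uniform law on $\Gamma$. The quantity averaged in \eqref{induct} is non-negative. We may therefore replace the directions by $\Gamma$ one at a time, losing a fixed factor each time. This gives $\|g\|_{U^{s'}} \gg 1$.
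\end{proof}

To reach the primes we need a version for functions bounded by a weight.

\begin{definition}[Polynomial forms condition]\label{pfc}
A weight $\nu: G \to \R^+$ obeys the \emph{polynomial forms condition of order $m_0$} if
$$ \E_z \E_{x \in G_r} \prod_{j=1}^m \nu(x+t_j(z)) = 1+o(1)$$
uniformly over the following data. We have $m \leq m_0$. The vector $z$ has $O(1)$ independent coordinates, each uniform on an arithmetic progression of length at least $M^{1/2}$ whose difference divides $W^d$. The $t_j$ are integer polynomials of degree $O(1)$. Throughout the range of $z$, we have $t_j(z)=O(N)$, and $r+t_j(z)$ is coprime to $W$. Finally, $t_i-t_j$ is non-constant modulo every prime $p>w$ when $i \neq j$.
\end{definition}

\begin{proposition}[Weighted local-to-global principle]\label{weighted}
Keep the notation of Proposition \ref{unweighted}, and let $r$ be coprime to $W$. Let $\nu$ obey the polynomial forms condition of order $4^{s'}$. If $f: G_r \to \R$ satisfies $|f| \leq \nu$ and $\|f\|_{U^{s'}}=o(1)$, then
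$$ \E_{\ell \in \LL} \|f\|_{(\ell)}^{2^s} \leq 4\eta^{1/2}+o(1).$$
\end{proposition}

\begin{proof}
Let $y$ and $y'$ be independent tuples of increments, each belonging to one of the local norms or to the global norm $U^{s'}$. Together they define an averaged box norm of dimension at most $2s'$. Consider the difference of two distinct vertices of the corresponding cube, as a polynomial in the underlying random variables. It has a non-constant monomial with coefficient $cb_\ell^{j}$, for some $j \geq 0$ and some fixed $c \neq 0$. So it is non-constant modulo every $p>w$ once $M$ is large. Consequently
\begin{equation}\label{cube}
\E_x \E_{y,y'} \prod_{(\omega,\omega') \in \Omega} \nu(x+\omega \cdot y+\omega' \cdot y') = 1+o(1)
\end{equation}
for every set $\Omega$ of vertices. In particular, in all these norms $\nu-1$ has norm $o(1)$, and $f$ has norm at most $1+o(1)$. Likewise $\|f\|_{(\ell)} \leq 1+o(1)$.

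With $y$ the increments of the local norm at $\ell$, define
$$ D_\ell(x) := \E_y \prod_{\omega \neq 0} f(x+\omega \cdot y), \qquad D := \E_{\ell \in \LL} D_\ell.$$
The quantity to be estimated is $\langle f,D \rangle$. Replacing $f$ by $\nu$ in $D_\ell$ gives a majorant for $|D_\ell|$, and by \eqref{cube} this majorant is within $o(1)$ of $1$ in $L^2$. So the truncation $\tilde D$ of $D$ to $[-1,1]$ satisfies $\|D-\tilde D\|_2=o(1)$. By \eqref{gcs} it follows that
\begin{equation}\label{dual}
\langle g,\tilde D \rangle \leq \E_{\ell \in \LL} \|g\|_{(\ell)}+o(1) \qquad \text{whenever } |g| \leq 1.
\end{equation}

Let $\DD$ be the convex hull of the functions
$$ x \mapsto \E_{y \in \Gamma^{s'}} \prod_{\omega \neq 0} g_\omega(x+\omega \cdot y), \qquad g_\omega: G_r \to [-1,1].$$
This set is compact and symmetric, and it contains $1$. It is closed under products: in a product of two such averages, over $y$ and $y'$, substitute $y'=y+z$ and condition on $z$. By \eqref{gcs},
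\begin{equation}\label{orth-1}
\langle f,F \rangle = o(1) \qquad \text{uniformly for } F \in \DD.
\end{equation}
We also have
\begin{equation}\label{orth-2}
\langle \nu-1,FF' \rangle = o(1) \qquad \text{uniformly for } F,F' \in \DD \cup \{D_\ell : \ell \in \LL\}.
\end{equation}
Indeed, it suffices to treat the generators of $\DD$ and the $D_\ell$. For these, apply \eqref{gcs} to the cube in \eqref{cube}. Place $\nu-1$ at the vertex $(0,0)$, the functions defining $F$ and $F'$ at the vertices $(\omega,0)$ and $(0,\omega')$, and $1$ at the other vertices.

Put $K := \kappa^{-2^{s'}}$. We claim that for large $M$ there is $F \in K\DD$ with $\|\tilde D-F\|_1 \leq 3\eta$. If not, the separating hyperplane theorem gives $g$ with $|g| \leq 1$ and
$$ \langle g,\tilde D \rangle \geq 3\eta+K \sup_{F \in \DD} \langle g,F \rangle \geq 3\eta+K\|g\|_{U^{s'}}^{2^{s'}}.$$
By \eqref{dual} and Proposition \ref{unweighted}, we then have $\|g\|_{U^{s'}} \geq \kappa$. So the right-hand side exceeds $1$, while the left-hand side does not. This proves the claim.

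Choose a fixed polynomial which, on $[-K,K]$, is within $\eta$ of truncation to $[-1,1]$. Let $F'$ be the result of applying it to $F$. Then $F' \in K'\DD$ for a fixed $K'$. Also $\|\tilde D-F'\|_1 \leq 4\eta$ and $|\tilde D-F'| \leq 3$, so $\|D-F'\|_2^2 \leq 12\eta+o(1)$. Using \eqref{orth-1}, the Cauchy--Schwarz inequality, and then \eqref{orth-2}, we conclude that
$$ \langle f,D \rangle \leq \langle \nu,1 \rangle^{1/2} \langle \nu,(D-F')^2 \rangle^{1/2}+o(1) = \|D-F'\|_2+o(1) \leq 4\eta^{1/2}+o(1). \qedhere$$
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{count}}

We first deduce Theorem \ref{main} from Theorem \ref{count}. Suppose that $\LL$ consists of $T(k,d,1/2)$ primes for which the conclusion of Theorem \ref{main} fails. For every large $M$, some $\ell \in \LL$ has $\mathcal{A}_\ell(M) \geq \mathfrak{S}_\ell/3$. This gives $\gg XM/\log^k M$ pairs $(x,a)$ for which all the $x+P_j(a,b_\ell)$ are primes exceeding $\ell$. For each of them the numbers
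$$ \frac{x}{b_\ell^d}+P_j\Big(\frac{a}{b_\ell}\Big) = \frac{x+P_j(a,b_\ell)}{b_\ell^d}$$
are prime elements of $\Z[1/\ell]$. By assumption, the points $(x/b_\ell^d,a/b_\ell)$ lie on a fixed plane curve. Such a curve contains only $O(X)$ of them, which is a contradiction.

We turn to Theorem \ref{count}. Let $w$ grow sufficiently slowly, let $N$ be the least multiple of $W^d$ with $N \geq 3X$, and identify $G$ with $\{1,\ldots,N\}$. Put $I_1 := (X,2X]$ and $I_j := (X/2,3X]$ for $j \geq 2$, and define
$$ \lambda := \frac{\phi(W)}{W}\theta, \qquad f_j := (\lambda-1)1_{I_j}.$$

\begin{lemma}[Global uniformity]\label{global}
For fixed $m$, and $w$ growing sufficiently slowly, $\|f_j\|_{U^m}=o(1)$ on every $G_r$ with $r$ coprime to $W$.
\end{lemma}

\begin{proof}
We use the main theorem of \cite{linprimes}, made unconditional by \cite{mobius}, \cite{gtz}. It concerns affine-linear forms with fixed, pairwise linearly independent linear parts and constant terms $O(Z)$. It states that the sum of the product of their von Mangoldt weights, over a convex subset of $[-Z,Z]^{m+1}$ on which they are positive, equals the volume times the product of the local densities, up to an error $o(Z^{m+1})$. Prime powers are negligible, so the same holds for $\theta$.

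Hold $w$ fixed, and parametrise a coset of $\Gamma$ in $G_r$ as $r'+W^dz$ with $0 \leq z<Z$. Divide the $m$-dimensional parallelepipeds in this coset according to how their vertices wrap around $G$, and impose the cutoffs $1_{I_j}$. This gives boundedly many convex regions, on each of which the vertices are forms of the above kind. The local densities at $p \leq w$ cancel the factors $\phi(W)/W$. Those at $p>w$ are $1+O_m(p^{-2})$. On expanding the product of the factors $\lambda-1$, we get $\|f_j\|_{U^m}^{2^m}=O_m(1/w)+o(1)$. Now let $w$ grow slowly.
\end{proof}

Next we recall the usual majorant. Fix $m_0$, and put $R := N^{1/(10m_0)}$. Let $\chi$ be a smooth real function supported on $[-1,1]$ with $\chi(0) \neq 0$ and $\int_0^1 \chi'(t)^2\,dt=1$. For $1 \leq x \leq N$ set
$$ \nu_0(x) := \frac{\phi(W)}{W} \log R \Big( \sum_{q \mid x} \mu(q)\chi\Big(\frac{\log q}{\log R}\Big) \Big)^2, \qquad \nu := \frac{1+\nu_0}{2},$$
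where $\mu$ is now the M\"obius function. Then $1_{I_j}$ and $|f_j|$ are $O_{m_0}(\nu)$. The following estimate is a variant of those in \cite{tz} and \cite[Appendix D]{linprimes}. We give the argument because our polynomials have large coefficients.

\begin{lemma}[Pseudorandomness]\label{sieve}
The weight $\nu$ obeys the polynomial forms condition of order $m_0$.
\end{lemma}

\begin{proof}
It suffices to treat $\nu_0$. For given $z$, divide $\{1,\ldots,N\}$ into at most $m+1$ intervals, on each of which $x+t_j(z)$ is represented by $x+c_j$, with $c_j=t_j(z)+u_jN$ and $u_j=O(1)$. Let $\Delta=\Delta(z)$ be the product of the numbers $t_i(z)-t_j(z)+uN$, over $i<j$ and over a bounded range of $u$ large enough to include every $c_i-c_j$.

Expand the divisor sums, and replace the number of solutions of each system of congruences by its expected value. This costs $O(R^{2m}W\log^m R/N)=o(1)$. Write $e^t\chi(t)=\int \psi(\tau)e^{-i\tau t}\,d\tau$, with $\psi$ rapidly decreasing. The resulting mean value on each interval is
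$$ \Big(\frac{\phi(W)}{W}\log R\Big)^m \int \prod_{p>w} E_p \prod_{j=1}^m \psi(\tau_j)\psi(\tau_j')\,d\tau_j\,d\tau_j',$$
where, with $\sigma_j=(1+i\tau_j)/\log R$ and $\sigma'_j=(1+i\tau'_j)/\log R$,
$$ E_p := \E_{x \in \Z/p\Z} \prod_j \big(1-\gamma_{p,j}1_{x+c_j=0}\big), \qquad \gamma_{p,j} := p^{-\sigma_j}+p^{-\sigma_j'}-p^{-\sigma_j-\sigma_j'}.$$
We always have $E_p=1+O(p^{-1-1/\log R})$, so the mean value is $O(\log^{O(1)}N)$. Moreover
$$ E_p = \Big(1+O\Big(\frac1{p^2}\Big)+O\Big(\frac{1_{p \mid \Delta}}{p}\Big)\Big) \prod_j \Big(1-\frac{\gamma_{p,j}}{p}\Big).$$
By the decay of $\psi$ we may restrict to $|\tau_j|,|\tau'_j| \leq \log^{1/2}R$. In this range the pole of $\zeta$ gives
$$ \prod_{p>w} \Big(1-\frac{\gamma_{p,j}}{p}\Big) = (1+o(1)) \frac{W}{\phi(W)\log R} \cdot \frac{(1+i\tau_j)(1+i\tau_j')}{2+i\tau_j+i\tau_j'}.$$
The last fraction is absolutely integrable against $\psi(\tau_j)\psi(\tau'_j)$, with integral $\int_0^1 \chi'(t)^2\,dt=1$. Now telescope the product of the factors $1+O(1/p)$ over $p \mid \Delta$ and use Mertens' theorem. For $\Delta \neq 0$ this shows that the mean value is
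$$ 1+o(1)+O\Big( \sum_{p>w,\ p \mid \Delta} \frac{\log^{O(1)}p}{p} \Big).$$

It remains to average over $z$. Each factor of $\Delta$ is a polynomial of bounded degree which is non-zero modulo every $p>w$. So $\Delta=0$ with probability $O(M^{-1/2})$, and for $w<p \leq \log^2 N$ we have $p \mid \Delta$ with probability $O(1/p)$. A non-zero $\Delta$ has $O(\log N)$ prime factors, so the primes $p>\log^2N$ contribute $o(1)$. Since $w \to \infty$, the average error is $o(1)$.
\end{proof}

For a fixed prime $\ell$, let $\Omega_\ell$ be the set of $(x_0,a_0) \in (\Z/W\Z)^2$ for which all the residues
$$ r_j := x_0+P_j(a_0,b_\ell)$$
are coprime to $W$. Given such a pair, $\E_a$ will denote the average over $1 \leq a \leq M$ with $a \equiv a_0 \pmod W$. The next proposition is proved by Bergelson's PET induction \cite{bergelson}, in the weighted form of \cite{tz}. What we need in addition is that the induction preserves homogeneity.

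\begin{proposition}[Homogeneous generalised von Neumann theorem]\label{gvn}
Let $1 \leq j \leq k$. There are $n,s=O_{k,d}(1)$, polynomials $R_1,\ldots,R_s$ as in Definition \ref{norms} depending only on $j,d$ and the $P_i$, and $0<c=c(k,d) \leq 1$, with the following property. Suppose that $m_0$ is large enough in terms of $k,d$. Fix $\ell$ and $\delta$, let $(x_0,a_0) \in \Omega_\ell$, and let $|g_1|,\ldots,|g_k| \leq \nu$. Then
$$ \Big| \E_{x \in G_{x_0}} \E_a \prod_{i=1}^k g_i(x+P_i(a,b_\ell)) \Big| \ll_{k,d} \big( \|g_j\|_{(\ell)}^{2^s}+\delta \big)^c+o(1),$$
where the norm is taken on $G_{r_j}$.
\end{proposition}

\begin{proof}
We consider averages of the form
$$ \Theta = \E_h \E_a \E_{x \in G_r} \prod_{P \in \FF} g_P\big(x+P(a,h,b_\ell)\big).$$
Here $h$ is a tuple of independent variables in $V$, and $\FF \subset \Z[a,h,b]$ is a fixed finite family of homogeneous polynomials of degree $d$ (zero is allowed). No two members of $\FF$ differ by a polynomial in $b$ alone. Every argument is coprime to $W$, and $|g_P| \leq \nu$. Each member of $\FF$ is labelled \emph{active} or \emph{inactive}, and $g_P=\nu$ for the inactive ones. Two polynomials are in the same \emph{class} if their difference does not involve $a$. Initially $\FF=\{P_1,\ldots,P_k\}$, all members are active, and they lie in different classes.

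By homogeneity, each monomial in $(a,h)$ of a difference $P-P'$ has as its coefficient a fixed integer times a power of $b_\ell$. So for large $M$ the differences are non-constant modulo every $p>w$, and Lemma \ref{sieve} applies to $\FF$.

\emph{The differencing step.} Choose an active \emph{pivot} $P_0 \in \FF$. Translating $x$, we subtract $P_0$ from every member of $\FF$. This changes the coset $G_r$ in a way that does not depend on $a$ or $h$. Let $\FF_0$ be the class of the pivot, whose members are now free of $a$.

Replace $a$ by $a+u$, and average over $u \in V$. The error comes from values of $a$ within $\delta M$ of $0$ or $M$. By Lemma \ref{sieve} it is at most an absolute multiple of $\delta$ for large $M$. Then apply the Cauchy--Schwarz inequality in $(x,a,h)$ with the weight $\prod_{P \in \FF_0} \nu(x+P)$, which has mean $1+o(1)$. We obtain
$$ |\Theta|^2 \ll \delta+\Theta'$$
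with an absolute implied constant. The average $\Theta'$ is of the same form, with two new variables $u,u' \in V$. The members of $\FF_0$ are retained and become inactive. Every other $P$ is replaced by the two polynomials $P(a+u)$ and $P(a+u')$, which keep the function and the label of $P$. These involve $u$ and $u'$ respectively, so it is still true that no two members differ by a polynomial in $b$ alone. Homogeneity and the residues of the arguments modulo $W$ are also preserved. Setting $u=u'$ shows that polynomials descended from different classes lie in different classes.

\emph{Reduction to linear polynomials.} We follow a \emph{target} $P_*$ carrying the function $g_j$. It starts as $P_j$, and passes at each step to the copy $P_*(a+u)$. Until the end of this stage, degrees are in $a$. Let $D_*$ be the largest degree of $P_*-P$ for active $P$. While $D_* \geq 2$, we perform the differencing step with a pivot satisfying $\deg(P_*-P_0)=D_*$. After subtraction of the pivot, the target has degree $D_*$, which is maximal among the active polynomials. Since $D_* \geq 2$, its two copies lie in different classes. So the target stays alone in its class, and at least one other class stays active.

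The first pivot is arbitrary subject to this condition. Later pivots are chosen as follows. If some active polynomial has smaller degree than the target, take one of least degree. Otherwise all active polynomials have the same degree, and we take one maximising $\deg(P_*-P_0)$. In both cases the pivot satisfies the condition and has least degree among the active polynomials.

Define the \emph{type} to be $(w_d,\ldots,w_1)$, where $w_i$ is the number of distinct leading coefficients of active polynomials of degree $i$. Discarding the $a$-free polynomials and duplicating the others leaves the type unchanged. Subtracting a pivot of least degree $i$ lowers $w_i$ by one, and does not change $w_{i'}$ for $i'>i$. So the type decreases lexicographically, and the process stops with $D_*=1$. As the family at most doubles in size at each step, K\"onig's lemma bounds the number of steps in terms of $k$ and $d$.

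\emph{The linear stage.} Let $h=(h_1,\ldots,h_n)$ be the variables introduced so far. There are now $s \geq 1$ active classes other than that of the target. For $P$ in the $i$th of them, $P_*-P$ equals $R_i(h,b)a$ plus terms free of $a$. The $R_i$ are distinct, non-zero, and homogeneous of degree $d-1$.

Perform the differencing step on these classes in turn, with new variables $u_i^{(0)},u_i^{(1)}$. After subtraction of the pivot, each remaining active class is linear in $a$, so its two copies form a single class. At the $i$th step the two copies of the target class are shifted by $R_iu_i^{(0)}$ and $R_iu_i^{(1)}$. After a last translation of $x$, we arrive at
$$ \E_{h,u} \E_{x \in G_{r_j}} \Big( \prod_{\omega \in \{0,1\}^s} g_j\Big(x+\sum_i R_i(h,b_\ell)u_i^{(\omega_i)}\Big) \Big) J(x,h,u),$$
where $J := \E_a \prod_P \nu(x+P)$, the product being over the inactive polynomials.

None of these lies in the target class, so each involves $a$. Thus Lemma \ref{sieve} applies to the vertices of the cube together with two copies of the inactive polynomials, taken at independent values $a,a'$. On expanding the square, it gives
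$$ \E_{h,u} \E_x \prod_\omega \nu\Big(x+\sum_i R_i(h,b_\ell)u_i^{(\omega_i)}\Big)\, |J(x,h,u)-1|^2 = o(1).$$
By the Cauchy--Schwarz inequality we may replace $J$ by $1$. The final average is therefore $\|g_j\|_{(\ell)}^{2^s}+o(1)$. If $s=1$, we repeat $R_1$, which does not decrease the norm. Combining the $O_{k,d}(1)$ steps proves the proposition.
\end{proof}

We can now finish the proof of Theorem \ref{count}. Choose $m_0=O_{k,d}(1)$ large enough for Proposition \ref{gvn}, and at least $4^{s'}$ for each of the $k$ local norms which that proposition supplies. Fix small $\eta_1,\delta>0$. Let $\LL$ be a finite set of primes whose size is at least $T_0(d,n,s,\eta_1)$ for each of these norms.

For $r$ coprime to $W$, let $Y_{\ell,j}(r)$ be the value of $\|f_j\|_{(\ell)}^{2^s}$ on $G_r$, in the norm attached to $j$. By Lemma \ref{sieve} we have $0 \leq Y_{\ell,j}(r) \ll_{k,d} 1$. By Lemmas \ref{global} and \ref{sieve}, Proposition \ref{weighted} applies to a constant multiple of $f_j$, and gives
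\begin{equation}\label{Y}
\E_{\ell \in \LL} Y_{\ell,j}(r) \ll_{k,d} \eta_1^{1/2}+o(1) \qquad \text{for every such } r.
\end{equation}

Split $\mathcal{A}_\ell(M)$ into residue classes modulo $W$. By the Chinese remainder theorem,
$$ \frac{|\Omega_\ell|}{W^2} \Big(\frac{W}{\phi(W)}\Big)^k = \prod_{p \leq w} \beta_p(b_\ell) = (1+o(1))\mathfrak{S}_\ell.$$
For $x \in I_1$, the choice of $A$ ensures that $x+P_j(a,b_\ell) \in I_j$ for all $j$. Since $P_1=0$, it follows that
$$ \frac{\mathcal{A}_\ell(M)}{\mathfrak{S}_\ell} = (1+o(1))\frac NX\, \E_{(x_0,a_0) \in \Omega_\ell} \E_{x \in G_{x_0}} \E_a \prod_{j=1}^k (1_{I_j}+f_j)\big(x+P_j(a,b_\ell)\big).$$
The term with no factor $f_j$ contributes $1+o(1)$. We bound the others by Proposition \ref{gvn} and Jensen's inequality. If $\pi_{\ell,j}$ denotes the law of $r_j$ for $(x_0,a_0)$ uniform in $\Omega_\ell$, this gives
\begin{equation}\label{almost}
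\E_{\ell \in \LL} \Big| \frac{\mathcal{A}_\ell(M)}{\mathfrak{S}_\ell}-1 \Big| \ll_{k,d} \sum_{j=1}^k \Big( \delta+\E_{\ell \in \LL} \int Y_{\ell,j}\,d\pi_{\ell,j} \Big)^c+o(1).
\end{equation}

To use \eqref{Y}, we compare $\pi_{\ell,j}$ with a measure that does not depend on $\ell$. Each $\pi_{\ell,j}$ is a product of local laws on $(\Z/p\Z)^\times$ for $p \leq w$. Let $\pi_j$ be the product measure whose factor at $p \mid B$ is the local law for $b=1$, and whose factor at $p \nmid B$ is uniform. There are three kinds of prime.
\begin{itemize}
\item If $p \mid B$ and $p \neq \ell$, then $b_\ell \equiv 1 \pmod p$, and the two local laws agree.
\item If $p \nmid B$, then for each $r \neq 0$ the polynomial $r+P_i(a,b_\ell)-P_j(a,b_\ell)$ in $a$ is non-zero modulo $p$. This holds for $p=\ell$ as well, since its constant term is then $r$. So each $r \neq 0$ arises from between $p-kd$ and $p$ pairs $(x_0,a_0)$. The local density is therefore $1+O_{k,d}(1/p)$. It has mean $1$, so its second moment is $1+O_{k,d}(p^{-2})$.
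\item If $p=\ell$ divides $B$, then for any $b$ at most $kp$ of the $p^2$ pairs are excluded. So the two local laws differ by $O_k(1/\ell)$ in total variation.
\end{itemize}
Thus $\pi_{\ell,j}$ is within $O_k(1/\ell)$ in total variation of a measure whose density with respect to $\pi_j$ has second moment $O_{k,d}(1)$. As $Y_{\ell,j}$ is bounded, the Cauchy--Schwarz inequality gives
$$ \int Y_{\ell,j}\,d\pi_{\ell,j} \ll_{k,d} \frac1\ell+\Big( \int Y_{\ell,j}\,d\pi_j \Big)^{1/2}.$$
Average this over $\ell$, and insert \eqref{Y} into \eqref{almost}. The result is
$$ \limsup_{M \to \infty}\ \E_{\ell \in \LL} \Big| \frac{\mathcal{A}_\ell(M)}{\mathfrak{S}_\ell}-1 \Big| \ll_{k,d} \Big( \delta+\eta_1^{1/4}+\frac{\log(1+|\LL|)}{|\LL|} \Big)^c.$$
Choose $\delta$ and $\eta_1$ small in terms of $k,d,\eta$, and then $T$ large. This proves Theorem \ref{count}.

\section{Further remarks}

Theorem \ref{main} also gives infinitely many solutions for admissible $P_1,\ldots,P_k$ in any number of variables, with non-constant differences, and with the same bound $C(k,d)$ on the exceptions. To see this, use the Chinese remainder theorem to choose $y_0$ witnessing admissibility at all $p \leq k$. Then restrict to a line $y_0+tv$, where $v$ is an integer vector at which no leading form of a difference $P_i-P_j$ vanishes. Admissibility at $p>k$ is automatic, because $x$ is free.

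The choice $R_1=\ldots=R_s=b^{d-1}$ in Proposition \ref{weighted}, together with Lemmas \ref{global} and \ref{sieve}, gives the statement about short intervals made in the abstract. For any $s$, $d$ and $\eta$, and any sufficiently large finite set $\LL$ of primes, the function $\lambda-1$ has $U^s$ norm at most $\eta+o(1)$ on average over $\ell \in \LL$ and over progressions of difference $Wb_\ell^{d-1}$ with about $X^{1/d}/W$ terms. This is an $\ell$-adic counterpart of the localisation requested in \cite[\S 4]{tz-multi}.

Conjecture \ref{conj} corresponds to the archimedean place. Our argument compares places with one another, and nothing in it prevents that particular place from being exceptional. For the same reason it does not give an error $o(1)$ for any individual $\ell$. The constant $\kappa$ comes from the Subspace Theorem, so we also obtain no effective bound for the first solution.

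Finally, the hypothesis that the differences $P_i-P_j$ are non-constant is essential to the proof. It is what keeps the target alone in its class in Proposition \ref{gvn}. Without it, Theorem \ref{main} would contain the twin prime conjecture for $\Z[1/\ell]$.

\end{document}
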